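# Word values with prescribed spectrum in special linear groups of large rank

Claude

*Autonomous unpublished manuscript*

**Abstract.** A non-trivial word $w$ in a free group defines a map $\mathrm{SL}_n^r\to\mathrm{SL}_n$, which is dominant by a theorem of Borel. Dominance does not show that a given matrix is a value, and for $n\ge3$ it has been an open question whether every characteristic polynomial occurs. We prove that it does as soon as $n$ is large in terms of $w$. More precisely, if $w$ is not a proper power, there is a constant $c(w)$ such that every $g\in\mathrm{SL}_n(K)$ whose eigenspaces have dimension at most $n/c(w)$ is a value of $w$. Here $K$ may be any algebraically closed field, any local field, or any finite field that is large in terms of $n$ and $w$. The proof uses weighted permutation representations in which a defect in one generator is felt, in the limit, at only one of its occurrences in the word.

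## 1. Introduction

Equations of the form $w(x_1,\dots,x_r)=g$, where $w$ belongs to a free group $F_r$ and $g$ is a given matrix, arise in the study of representation varieties and in Waring problems for simple groups [8, 10, 14]. The basic result on such equations is Borel's theorem [3]. In a connected semisimple group over an algebraically closed field, the equation is solvable for generic $g$ whenever $w\ne1$. Whether it is solvable for every $g$ in a complex adjoint group is a long-standing question [8, 12].

This paper concerns the group $\mathrm{SL}_n$, where even the possible spectra of the values have not been determined. For $n=2$ every trace occurs [2]. Gordeev, Kunyavskii and Plotkin [7] used this to show that every regular semisimple element is a value in all simple groups except those of types $A_k$ with $k\ge2$, $D_{2k+1}$ and $E_6$. The case of $\mathrm{SL}_n$ with $n\geq3$ was left open.

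In large rank, Elkasapy and Thom [5] proved surjectivity on $\mathrm{SU}(n)$ for infinitely many $n$, for two-letter words outside the second derived subgroup. Schneider and Thom [18] treated all words and showed that their values become dense in the normalised rank metric. This is an approximate form of conjectures of Shalev and Larsen, which predict surjectivity in large rank. Over finite fields and in fixed rank, the values form a positive proportion of the group [13], but words that are not proper powers can still miss a conjugacy class [11].

We settle the question about spectra for every word and all sufficiently large $n$. For a word that is not a proper power, Theorem 5.3 solves the equation exactly whenever the eigenspaces of $g$ have dimension at most $n/c(w)$. This includes all regular elements, semisimple or not, and leaves out a set whose codimension grows quadratically in $n$. The result holds in every characteristic, and over $\mathbb R$ and $\mathbb Q_p$ as well as $\mathbb C$. We are not aware of an earlier proof that an arbitrary word attains every characteristic polynomial in some dimension $n\ge3$. We do not prove full surjectivity, and our lower bound on $n$ depends on $w$.

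The obstacle to solving a word equation is that a change in one generator takes effect at every occurrence of that generator. We remove it by conjugating a suitable permutation representation by a diagonal matrix whose entries are powers of a parameter $\varepsilon$. As $\varepsilon\to0$, certain changes survive at one occurrence and disappear at all the others. The limiting equation is a pole placement problem, which we solve with the polynomial matrix methods of Rosenbrock [17] and Fuhrmann [6]. Schreier graphs were used to construct word values in [18]. The idea of singling out one occurrence of a letter by a height function comes from one-relator group theory [4, 15].

Section 2 fixes notation and computes the effect of a defect in one generator. Section 3 collects the facts we need about block companion matrices. In Section 4, we construct the permutation representation and its weights. Section 5 solves the limiting equation and lifts its solutions, which gives the main theorem. Section 6 treats proper powers and finite fields, and Section 7 describes what rAppendix A recalls the notion of a large field.

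## 2. Word maps on special linear groups

Let $K$ be a field with algebraic closure $\bar K$. For $g\in\mathrm{GL}_n(K)$, put
$$
\nu(g):=\max_{\lambda\in\bar K}\dim\ker(g-\lambda I).
$$
This is the number of invariant factors of $g$, and hence the least number of generators of $K^n$ as a $K[g]$-module. We call $g$ *regular* if $\nu(g)=1$.

Let $a_1,\dots,a_r$ be a basis of $F_r$. We identify $\mathrm{SL}_n(K)^r$ with the set of homomorphisms $\rho\colon F_r\to\mathrm{SL}_n(K)$, so that the word map of $w$ is $\rho\mapsto\rho(w)$.

**Definition 2.1.** A matrix $g\in\mathrm{SL}_n(K)$ is a *value* of $w$ if $g=\rho(w)$ for some $\rho\in\mathrm{SL}_n(K)^r$. It is a *submersive value* if $\rho$ can be chosen so that the differential of the word map at $\rho$ is surjective.

Both properties are invariant under conjugation by $\mathrm{GL}_n(K)$. We need only one earlier result on word maps.

**Proposition 2.2** (Borel [3]). *If $w\neq1$, the word map $\mathrm{SL}_n^r\to\mathrm{SL}_n$ is dominant. In particular, if $K$ is infinite, some regular element of $\mathrm{SL}_n(K)$ is a value of $w$.*

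The second assertion holds because the regular elements form a non-empty open set and $\mathrm{SL}_n(K)$ is Zariski dense in $\mathrm{SL}_n$.

### 2.1. Representations with a defect

Until the end of Section 5, $w$ is non-trivial and not a proper power. An automorphism of $F_r$ changes neither the values nor the submersive values of a word. We may therefore assume that
$$
w=w_\ell\cdots w_2w_1
$$
is cyclically reduced, that every generator occurs in it, and that $w_1=a:=a_1$. Put $v_0=1$ and $v_j=w_j\cdots w_1$.

Let $1=j_1<\dots<j_d$ be the positions of the letters $a^{\pm1}$. If $d=1$, we can solve for $\rho(a)$, and every matrix is a submersive value. We assume from now on that $d\ge2$, so that $\ell\ge3$. Write $w_{j_t}=a^{\eta_t}$ and define
$$
u_t:=\begin{cases}v_{j_t-1},&\eta_t=1,\\ v_{j_t},&\eta_t=-1.\end{cases}
$$
Then $u_1=1$ and $\eta_1=1$. Since $w$ is cyclically reduced, the lengths of $u_1,\dots,u_d$ are distinct elements of $\{0,\dots,\ell-1\}$.

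**Lemma 2.3.** *Let $\sigma$ be a representation of $F_r$ and let $N$ be invertible. Define $\rho$ by $\rho(a)=\sigma(a)N$ and $\rho(a_i)=\sigma(a_i)$ for $i\ge2$. Then*
$$
\rho(w)=\sigma(w)N_d\cdots N_1,\qquad N_t:=\sigma(u_t)^{-1}N^{\eta_t}\sigma(u_t).
$$

*Proof.* The matrix $\sigma(v_j)^{-1}\rho(v_j)$ is obtained from $\sigma(v_{j-1})^{-1}\rho(v_{j-1})$ by multiplying on the left by $\sigma(v_j)^{-1}\rho(w_j)\sigma(v_{j-1})$. This factor equals $N_t$ if $j=j_t$, and equals $I$ otherwise. ∎

## 3. Perturbed block companion matrices

The material of this section is classical in linear systems theory [6, 17]. We include the short proofs because the explicit formulas are needed later.

Let $\mathbf k=(k_1,\dots,k_s)$ be a tuple of positive integers, and put
$$
\mathcal P_{\mathbf k}:=\{f\in K[z]^s:\deg f_i<k_i\text{ for all }i\}.
$$
Let $C_{\mathbf k}\colon\mathcal P_{\mathbf k}\to K^s$ be the map whose $i$-th component is the coefficient of $z^{k_i-1}$ in $f_i$. An $s\times s$ polynomial matrix $P$ has *type* $\mathbf k$ if the columns of $P-\operatorname{diag}(z^{k_1},\dots,z^{k_s})$ lie in $\mathcal P_{\mathbf k}$. Its *companion operator* on $\mathcal P_{\mathbf k}$ is
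$$
A_Pf:=zf-P\,C_{\mathbf k}f. \tag{3.1}
$$
For $s=1$ this is the usual companion matrix.

Let $R(z)$ be the matrix of the evaluation map $f\mapsto f(z)$. Then (3.1) says that $R(z)(z-A_P)=P(z)C_{\mathbf k}$, and so
$$
P(z)\,C_{\mathbf k}(z-A_P)^{-1}=R(z). \tag{3.2}
$$

### 3.1. Eigenvectors and perturbations

**Lemma 3.1.** *For $\lambda\in\bar K$, we have $\dim\ker(A_P-\lambda)=\dim\ker P(\lambda)$.*

*Proof.* The equation $A_Pf=\lambda f$ reads $(z-\lambda)f=P\,C_{\mathbf k}f$. Hence $C_{\mathbf k}$ maps the first kernel to the second, with inverse $e\mapsto Pe/(z-\lambda)$. ∎

**Lemma 3.2.** *Let $P$ and $Q$ have type $\mathbf k$, with $P(0)=Q(0)$. Then $B:=(P-Q)/z$ maps $K^s$ into $\ker C_{\mathbf k}$, and*
$$
A_P(I+BC_{\mathbf k})=A_Q.
$$

*Proof.* The $i$-th row of $B$ has degree less than $k_i-1$. Thus $C_{\mathbf k}B=0$, and (3.1) gives $A_PB=P-Q$. The identity follows from (3.1). ∎

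### 3.2. Reduction to companion form

**Lemma 3.3.** *Let $V$ have dimension $k_1+\dots+k_s$, and let $A\colon V\to V$ and $C\colon V\to K^s$ be linear. Suppose that $P$ has type $\mathbf k$ and that $P(z)C(z-A)^{-1}$ is polynomial in $z$. Then*
$$
\Theta v:=P(z)C(z-A)^{-1}v
$$
*defines a map $V\to\mathcal P_{\mathbf k}$ with $C_{\mathbf k}\Theta=C$ and $\Theta A=A_P\Theta$. If $\ker C$ contains no eigenvector of $A$ over $\bar K$, then $\Theta$ is an isomorphism.*

*Proof.* At infinity, $C(z-A)^{-1}v=z^{-1}Cv+O(z^{-2})$. Therefore $\Theta v\in\mathcal P_{\mathbf k}$ and $C_{\mathbf k}\Theta v=Cv$. Moreover,
$$
\Theta Av=z\Theta v-PCv=A_P\Theta v.
$$
It follows that $\ker\Theta$ is an $A$-invariant subspace of $\ker C$. Under the last hypothesis it is zero. ∎

Given $g\in\mathrm{GL}_n(K)$ and $b_1,\dots,b_s\in K^n$, consider the vectors
$$
g^jb_i,\qquad 1\le i\le s,\quad 0\le j<k_i. \tag{3.3}
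$$
Suppose they form a basis, and identify $g^jb_i$ with $z^je_i\in\mathcal P_{\mathbf k}$, where $e_1,\dots,e_s$ is the standard basis of $K^s$. Then $g$ becomes $A_Q$, where the $i$-th column of $Q$ is $z^{k_i}e_i$ minus the image of $g^{k_i}b_i$.

**Lemma 3.4.** *Let $s=\nu(g)$. There is a basis of the form (3.3) with $k_i\ge\lfloor n/s\rfloor$ for all $i$.*

*Proof.* The rational canonical form gives some basis of the form (3.3). Choose one for which $\sum k_i^2$ is least, and suppose that $k_i\ge k_j+2$. Replace $(k_i,k_j)$ by $(k_i-1,k_j+1)$, and replace $b_j$ by
$$
b_j'=b_j+\mu g^{k_i-k_j-1}b_i.
$$
The new vectors other than $g^{k_j}b_j'$ span the same hyperplane as the old vectors other than $g^{k_i-1}b_i$. The remaining vector $g^{k_j}b_j+\mu g^{k_i-1}b_i$ lies outside this hyperplane for $\mu=0$ or $\mu=1$. This contradicts minimality, so the $k_i$ differ by at most one. ∎

## 4. Weighted Schreier graphs and localisation of the defect

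We now construct a representation for which all factors but $N_1$ in Lemma 2.3 tend to the identity. The combinatorial part of the construction depends only on $w$.

### 4.1. Orbits and their neighbours

Let $X$ be a finite left $F_r$-set. Its Schreier graph has an edge $(x,i)$ from $x$ to $a_ix$ for each $x\in X$ and $1\le i\le r$. By an *orbit* we always mean an orbit of $\langle w\rangle$.

The *track* of an orbit $\gamma$ is the closed path that starts at a point of $\gamma$ and reads the sequence $w_1,\dots,w_\ell$ exactly $|\gamma|$ times. It visits the vertices $v_jx$, with $x\in\gamma$ and $0\le j<\ell$. We call $j$ the *phase* of such a visit.

**Definition 4.1.** The *neighbours* of a point $y\in X$ are the orbits of $u_2^{-1}y,\dots,u_d^{-1}y$.

The track of the orbit of $u_t^{-1}y$ visits $y$ at phase $|u_t|$.

**Lemma 4.2.** *For every even $p\ge2$, there is an $F_r$-set $X$ of cardinality $m=\ell!\,p^{\,r\cdot\ell!}$ with the following properties.*

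1. *Every generator acts as an even permutation.*
2. *Every orbit has at least $p$ points.*
3. *For every orbit $\gamma$, the $(d-1)|\gamma|$ neighbours of its points are distinct from each other and from $\gamma$.*

*Proof.* **Step 1.** We first make all tracks simple, using M. Hall's completion argument [9]. Since $w$ is cyclically reduced, the rules $w_j\cdot(j-1)=j$ define a partial injection of $\mathbb Z/\ell$ for each generator. Extend these to permutations. We obtain a homomorphism $F_r\to S_\ell$, through which $F_r$ acts on $X_0:=S_\ell$ by left multiplication.

For $x\in X_0$, the equivariant map $y\mapsto(yx^{-1})(0)$ sends $v_jw^ix$ to $j$. Hence two visits of a track to the same vertex have the same phase, and are then the same visit. So every track in $X_0$ is a simple cycle. The same argument applies to any $F_r$-set with an equivariant map to $X_0$.

**Step 2.** Let $E$ be the edge set of the Schreier graph of $X_0$, and put
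$$
X:=X_0\times(\mathbb Z/p)^E,\qquad a_i(x,\xi):=(a_ix,\ \xi+\delta_{(x,i)}).
$$
Along a path, $\xi$ changes by the signed count of the edges traversed in $X_0$.

The action of $a_i$ is the composition of $(x,\xi)\mapsto(x,\xi+\delta_{(x,i)})$ and $(x,\xi)\mapsto(a_ix,\xi)$. The first consists of an even number of $p$-cycles, and the second of an even number of copies of one permutation. This proves (1). One circuit of a track in $X_0$ changes $\xi$ by a non-zero vector with entries in $\{0,\pm1\}$. Such a vector has order $p$, which proves (2).

**Step 3.** Tracks are simple and the phases $|u_t|$ are distinct. Hence the neighbours of a single point are distinct from each other and from its own orbit. To prove (3), it remains to show the following: if the track of an orbit $\gamma'$ visits two different points $y=(x,\xi)$ and $y'=(x',\xi')$ of $\gamma$, then $\gamma'=\gamma$.

Let $\beta$ and $\beta'$ be the tracks in $X_0$ covered by those of $\gamma$ and $\gamma'$. Following the track of $\gamma$ from $y$ to $y'$ gives
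$$
\xi'-\xi=[\alpha]+\mu[\beta]
$$
for some $\mu\in\mathbb Z/p$. Here $\alpha$ is the arc of $\beta$ from $x$ to $x'$, which is empty if $x=x'$.

If $x=x'$, then $\mu\ne0$, and the support of $\xi'-\xi$ is all of $\beta$. If $x\ne x'$, the support contains $\alpha$ or its complement in $\beta$, because $\mu+1$ and $\mu$ cannot both vanish. Both $x$ and $x'$ have phase zero on $\beta$. So in either case the support contains $\ell$ consecutive edges of $\beta$ that start at phase zero and spell $w$.

Following the track of $\gamma'$ instead shows that this support lies in $\beta'$. Since $\beta'$ is simple, it traverses those $\ell$ edges consecutively. It cannot traverse them backwards, because $w$ is not conjugate to $w^{-1}$ in a free group. It therefore traverses them forwards, and it starts them at phase zero because $w$ is not a proper power.

Thus $\beta$ and $\beta'$ are the track of the same orbit. This track visits $x$ only at phase zero, so the track of $\gamma'$ visits $y$ at phase zero. This means that $y\in\gamma'$. ∎

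### 4.2. Weights

Fix an even integer $p>d$ such that
$$
3m\,(1-3^{1-d})^{p-d}<1. \tag{4.1}
$$
This is possible because $m$ is polynomial in $p$. From now on, $X$ and $m$ are those of Lemma 4.2 for this $p$.

Adjoin an extra symbol $*$ to $X$. Given a function $\psi\colon X\to\mathbb Z$ that is constant on orbits, define
$$
h_t(y):=\psi(y)-\psi(u_t^{-1}y)\quad(y\in X),\qquad h_t(*):=0.
$$
Write $y\succ y'$ if $h_t(y)>h_t(y')$ for all $t=2,\dots,d$. This is a strict partial order on $X\cup\{*\}$.

**Proposition 4.3.** *There are a function $\psi$, an enumeration $\gamma_1,\dots,\gamma_J$ of the orbits, and distinct points $x_j,y_j\in\gamma_j$ such that*

1. *$x_1\succ y$ for every $y\in X\cup\{*\}$ other than $x_1$;*
2. *$x_{j+1}\succ y_j$ for $1\le j<J$, and $*\succ y_J$.*

*Proof.* Choose any point $x_1$. Set $\psi=2$ on its orbit $\gamma_1$ and $\psi=-2$ on its neighbours, and call these $d$ orbits *marked*. On the other orbits, choose $\psi$ independently and uniformly from $\{-1,0,1\}$.

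Say that a point has *colour* $\tau\in\{-1,0,1\}$ if $\psi=\tau$ on all its neighbours. By Lemma 4.2, each orbit has at least $p-d$ points with no marked neighbour, and their sets of neighbours are disjoint. The probability that a given orbit has no point of a given colour is therefore at most $(1-3^{1-d})^{p-d}$. By (4.1), we can choose $\psi$ so that every orbit contains points of all three colours. In particular, $\psi$ takes all five values $-2,\dots,2$.

We have $h_t(x_1)=4$ for all $t\ge2$. If $h_t(y)=4$ for some $t$, then $y$ lies in $\gamma_1$ and shares a neighbour with $x_1$, so $y=x_1$. This proves (1).

List the orbits in non-increasing order of $\psi$. Then $\psi(\gamma_{j+1})\ge\psi(\gamma_j)-1$ and $\psi(\gamma_J)=-2$. Choose $y_j\in\gamma_j$ of colour $1$, and for $j\ge2$ choose $x_j\in\gamma_j$ of colour $-1$. Since $x_1$ has no colour, $x_j\neq y_j$ for all $j$. For $t\ge2$,
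$$
h_t(x_{j+1})=\psi(\gamma_{j+1})+1>\psi(\gamma_j)-1=h_t(y_j),
$$
and $h_t(y_J)=-3<0$. This proves (2). ∎

### 4.3. Localisation at one occurrence

Let $s\ge1$ and let $V_*$ be a finite-dimensional $K$-vector space. Put
$$
V:=\bigoplus_{y\in X}V_y\ \oplus\ V_*,\qquad V_y:=K^s .
$$
The group $F_r$ acts on $\bigoplus_{y\in X}V_y$ by permuting the summands. Let $D$ be the action of $w$. Define
$$
\mathfrak n:=\bigoplus_{y\succ y'}\operatorname{Hom}(V_y,V_{y'}),\qquad\mathcal N:=I+\mathfrak n,
$$
where $y$ and $y'$ range over $X\cup\{*\}$. Since $\mathfrak n$ is a nilpotent subalgebra of $\operatorname{End}(V)$, the set $\mathcal N$ is a subgroup of $\mathrm{SL}(V)$.

**Proposition 4.4.** *For $\pi\in\mathrm{SL}(V_*)^r$, $N\in\mathcal N$ and $\varepsilon\ne0$, there is a representation $\rho_\varepsilon\in\mathrm{SL}(V)^r$, given by a morphism in $(\varepsilon,\pi,N)$, with the following property. The map $(\varepsilon,\pi,N)\mapsto\rho_\varepsilon(w)$ extends to a morphism at $\varepsilon=0$, where its value is*
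$$
(D\oplus\pi(w))\,N .
$$

*Proof.* Let $\theta$ be the direct sum of the permutation representation and $\pi$. It takes values in $\mathrm{SL}(V)$ by Lemma 4.2(1). Let $\Lambda$ act as $\varepsilon^{\psi(y)}$ on $V_y$ for $y\in X$, and as the identity on $V_*$. Let $\rho_\varepsilon$ be the representation obtained in Lemma 2.3 from $\sigma=\Lambda\theta\Lambda^{-1}$ and $N$.

Since $\psi$ is constant on orbits, $\sigma(w)=D\oplus\pi(w)$. Also $\sigma(u_t)=\Delta_t\theta(u_t)$, where $\Delta_t$ acts as $\varepsilon^{h_t(y)}$ on $V_y$ for $y\in X\cup\{*\}$. Hence $N_1=N$ and
$$
N_t=\theta(u_t)^{-1}\,\Delta_t^{-1}N^{\eta_t}\Delta_t\,\theta(u_t).
$$
The map $M\mapsto\Delta_t^{-1}M\Delta_t$ multiplies $\operatorname{Hom}(V_y,V_{y'})$ by $\varepsilon^{h_t(y)-h_t(y')}$. For $t\ge2$, this exponent is positive on every summand of $\mathfrak n$. As $N^{\pm1}\in I+\mathfrak n$, each $N_t$ with $t\geq 2$ is polynomial in $\varepsilon$ with constant term $I$. ∎

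## 5. Existence, transversality and lifting of solutions

We first solve the equation at $\varepsilon=0$, in a way that varies algebraically with the right-hand side. This gives the transversality needed to pass to $\varepsilon\ne0$.

### 5.1. The limiting equation

Fix $\mathbf k=(k_1,\dots,k_s)$ with all $k_i>m$, and put $n=\sum k_i$. Let $\mathbf k'=(k_1-m,\dots,k_s-m)$ and take $V_*=\mathcal P_{\mathbf k'}$, so that $\dim V=n$. Define
$$
C\colon V\to K^s,\qquad Cv:=v_{x_1}.
$$
Let $N_0$ be the map that adds $v_{x_{j+1}}$ to $v_{y_j}$ for each $j<J$, adds $C_{\mathbf k'}v_*$ to $v_{y_J}$, and leaves the other components unchanged.

By Proposition 4.3(2), we have $N_0\in\mathcal N$. By Proposition 4.3(1), we have $I+BC\in\mathcal N$ for every linear map $B\colon K^s\to\ker C$. For $g'\in\operatorname{End}(V_*)$, put
$$
A(g'):=(D\oplus g')N_0 .
$$
Consider the morphism
$$
\begin{gathered}
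\Phi\colon\operatorname{Iso}(V,K^n)\times\mathrm{SL}(V_*)\times\operatorname{Hom}(K^s,\ker C)\longrightarrow\mathrm{SL}_n,\\
\Phi(T,g',B):=T\,A(g')(I+BC)\,T^{-1}.
\end{gathered}
$$

**Proposition 5.1.** *Let $g\in\mathrm{SL}_n(K)$ be similar to $A_Q$, where $Q$ has type $\mathbf k$. Let $P$ have type $\mathbf k'$, with $P(0)=Q(0)$. Then $A_P\in\mathrm{SL}(V_*)$, and $\Phi$ has a section, defined over $K$ on a Zariski neighbourhood of $g$, whose second component at $g$ is $A_P$. If $s=1$, this component is constant.*

*Proof.* By Lemma 3.1, the matrix $Q(0)=P(0)$ is invertible, and hence so is $A_P$. Write $A=A(A_P)$.

**Step 1.** We show that $\ker C$ contains no eigenvector of $A$ over $\bar K$. Suppose that $Av=\lambda v$ and $v_{x_1}=0$. As $A$ is invertible, we may assume $\lambda\ne0$. The eigenvalue equation gives
$$
\begin{aligned}
\lambda v_{wy}&=v_y &&\text{for } y\in X\setminus\{y_1,\dots,y_J\},\\
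\lambda v_{wy_j}&=v_{y_j}+v_{x_{j+1}} &&\text{for } j<J,\\
\lambda v_{wy_J}&=v_{y_J}+C_{\mathbf k'}v_* .
\end{aligned}
$$
By the first line, if $v$ vanishes at one point of $\gamma_j$, it vanishes on all of $\gamma_j$. For $j<J$, the second line then gives $v_{x_{j+1}}=0$. By induction $v$ vanishes on $X$, and the third line gives $C_{\mathbf k'}v_*=0$. Now $A_Pv_*=\lambda v_*$ reads $(z-\lambda)v_*=0$, so $v=0$.

**Step 2.** We identify $A$ with a companion operator. In the decomposition $V=(K^X\otimes K^s)\oplus V_*$, we have
$$
A=\begin{pmatrix}A_0\otimes I&b\otimes C_{\mathbf k'}\\0&A_P\end{pmatrix},
\qquad
C=\begin{pmatrix}\phi\otimes I&0\end{pmatrix}.
$$
Here $A_0\in\mathrm{SL}(K^X)$, the vector $b$ is the basis vector at $wy_J$, and $\phi$ is the coordinate at $x_1$. Let $\chi(z)=\det(z-A_0)$. It is monic of even degree $m$, so $\chi(0)=1$.

The two blocks of $C(z-A)^{-1}$ are
$$
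\phi(z-A_0)^{-1}\otimes I
\qquad\text{and}\qquad
\bigl(\phi(z-A_0)^{-1}b\bigr)\,C_{\mathbf k'}(z-A_P)^{-1}.
$$
By Cramer's rule and (3.2), both become polynomial after multiplication on the left by $\chi P$. The matrix $\chi P$ has type $\mathbf k$. Lemma 3.3 and Step 1 therefore give an isomorphism $\Theta\colon V\to\mathcal P_{\mathbf k}$ that carries $(A,C)$ to $(A_{\chi P},C_{\mathbf k})$.

Since $(\chi P)(0)=Q(0)$, Lemma 3.2 shows that
$$
B:=\Theta^{-1}\circ\frac{\chi P-Q}{z}
$$
maps $K^s$ into $\ker C$ and satisfies
$$
\Theta\,A(I+BC)\,\Theta^{-1}=A_Q. \tag{5.1}
$$
Taking determinants gives $\det A_P=1$. Thus $g$ lies in the image of $\Phi$.

**Step 3.** We let $g$ vary. The similarity with $A_Q$ provides vectors $b_1,\dots,b_s$ for which (3.3) is a basis. For $\tilde g$ in a Zariski neighbourhood of $g$, the vectors $\tilde g^{\,j}b_i$ still form a basis. This identifies $\tilde g$ with $A_{\tilde Q}$, where the coefficients of $\tilde Q$ are regular functions of $\tilde g$. Put
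$$
\tilde P:=P+\tilde Q(0)-Q(0).
$$
Apply Steps 1 and 2 to $\tilde P$ and $\tilde Q$. The formulas for $\Theta$ and $B$ show that their entries are regular functions of $\tilde g$, so (5.1) gives the required section. If $s=1$, then $\tilde Q(0)=(-1)^n$ for all $\tilde g$, and so $\tilde P=P$. ∎

### 5.2. Lifting

We now assume that $K$ is *large* in the sense of Pop; see Appendix A. Algebraically closed fields and local fields are large, and every large field is infinite.

**Proposition 5.2.** *Let $K$ be large, and let $g$, $Q$ and $P$ be as in Proposition 5.1. Suppose that $A_P$ is a submersive value of $w$, or that $s=1$ and $A_P$ is a value of $w$. Then $g$ is a submersive value of $w$.*

*Proof.* Choose $\pi_0\in\mathrm{SL}(V_*)^r$ with $\pi_0(w)=A_P$. In the first case, choose it so that the word map has surjective differential at $\pi_0$. Let $(T_0,A_P,B_0)$ be the value at $g$ of the section in Proposition 5.1.

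Apply Proposition 4.4 with $N=N_0(I+BC)$, and put
$$
\Psi_\varepsilon(T,\pi,B):=T\rho_\varepsilon(w)T^{-1}.
$$
This extends to a morphism at $\varepsilon=0$, with
$$
\Psi_0(T,\pi,B)=\Phi(T,\pi(w),B).
$$
In particular, $\Psi_0(T_0,\pi_0,B_0)=g$.

The differential of $\Psi_0$ at this point is surjective. In the first case, this holds because $\Phi$ has a local section and $\pi\mapsto\pi(w)$ has surjective differential at $\pi_0$. In the second case, the section has constant second component, so variations of $T$ and $B$ alone suffice.

Lemma A.2 gives $\varepsilon\in K^\times$ and a $K$-point at which $\Psi_\varepsilon$ has value $g$ and surjective differential. For $\varepsilon\ne0$, the map $\Psi_\varepsilon$ is the composition of $(T,\pi,B)\mapsto T\rho_\varepsilon T^{-1}$ with the word map. Hence $g$ is a submersive value. ∎

The main theorem follows by applying this proposition twice.

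**Theorem 5.3.** *Let $w\in F_r$ be non-trivial and not a proper power. There is a constant $c(w)$ with the following property. If $K$ is a large field and $g\in\mathrm{SL}_n(K)$ satisfies*
$$
\nu(g)\le\frac{n}{c(w)},
$$
*then $g$ is a submersive value of $w$ on $\mathrm{SL}_n(K)$. In particular, for $n\ge c(w)$, every regular element of $\mathrm{SL}_n(K)$ is a value of $w$.*

*Proof.* The case $d=1$ was settled in Section 2.1. Otherwise we take $c(w)=2m$.

**Step 1.** Suppose that $g$ is regular and $n>m$. By Proposition 2.2, there is a regular value $g'\in\mathrm{SL}_{n-m}(K)$. Let $Q$ and $P$ be the characteristic polynomials of $g$ and $g'$. Then $g$ is similar to $A_Q$ and $g'$ is similar to $A_P$. Since $m$ is even, $P(0)=(-1)^{n-m}=Q(0)$. Proposition 5.2 with $s=1$ shows that $g$ is a submersive value.

**Step 2.** Suppose that $s=\nu(g)\ge2$ and $n\ge2ms$. By Lemma 3.4, $g$ is similar to $A_Q$, where $Q$ has type $\mathbf k$ and $k_i\ge2m\ge m+2$ for all $i$. For an $s\times s$ matrix $Z$, put
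$$
P_Z(z):=\operatorname{diag}(z^{k_1-m},\dots,z^{k_s-m})+zZ+Q(0).
$$
This matrix has type $\mathbf k'$, and $P_Z(0)=Q(0)$ is invertible.

For $\lambda\ne0$, the map $Z\mapsto P_Z(\lambda)$ is an affine isomorphism. Matrices with kernel of dimension at least two have codimension four. Hence the pairs $(\lambda,Z)$ with $\dim\ker P_Z(\lambda)\ge2$ form a variety of dimension $s^2-3$, whose projection to the space of matrices $Z$ is not dense. As $K$ is infinite, some $Z$ with entries in $K$ avoids this projection.

For this $Z$, the operator $A_{P_Z}$ is regular by Lemma 3.1 and has determinant one by Proposition 5.1. It acts on a space of dimension $n-ms\ge ms>m$, so it is a submersive value by Step 1. Proposition 5.2 now shows that $g$ is a submersive value. ∎

**Remark 5.4.** The constant is effective and independent of the field. From (4.1) one obtains $\log\log c(w)=O(\ell\log\ell)$. Proper powers must be excluded. For example, a real matrix with a simple negative eigenvalue is not the square of a real matrix.

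## 6. Algebraically closed and finite fields

Over an algebraically closed field, extracting roots extends the result to all non-trivial words. Part (1) of the next theorem is the answer to the question about spectra.

**Theorem 6.1.** *Let $K$ be algebraically closed and let $w\ne1$. Write $w=u^e$, where $e\geq1$ and $u$ is not a proper power. Put $c=c(u)$ and suppose that $n\ge c$.*

1. *Every monic polynomial of degree $n$ with constant term $(-1)^n$ is the characteristic polynomial of a value of $w$ on $\mathrm{SL}_n(K)$.*
2. *Every diagonalisable $g\in\mathrm{SL}_n(K)$ with $\nu(g)\le n/c$ is a value of $w$. In particular, every regular semisimple element is a value.*
3. *If $e\ne0$ in $K$, then the class of every $g\in\mathrm{GL}_n(K)$ with $\nu(g)\le n/c$ is a value of $w$ on $\mathrm{PGL}_n(K)$.*

*Proof.* Suppose that $\lambda_1\cdots\lambda_n=1$. Choose $e$-th roots $\mu_i$ of $\lambda_i$ for $i<n$, and put $\mu_n=(\mu_1\cdots\mu_{n-1})^{-1}$. Then $\mu_n^e=\lambda_n$. The companion matrix of $\prod(z-\mu_i)$ is a value of $u$ by Theorem 5.3. Its $e$-th power is a value of $w$ with characteristic polynomial $\prod(z-\lambda_i)$. This proves (1).

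If $g_1^e=g$, then each eigenspace of $g_1$ lies in an eigenspace of $g$, so $\nu(g_1)\le\nu(g)$. In case (2), the same choice of roots gives such a $g_1$ in $\mathrm{SL}_n(K)$. In case (3), the binomial series on each Jordan block gives $g_1\in\mathrm{GL}_n(K)$, and we rescale it to have determinant one. In both cases, apply Theorem 5.3 to $u$ and $g_1$. ∎

The set left out by Theorem 5.3 is small. The matrices in $\mathrm{GL}_n$ with $\nu(g)>s$ form a closed set of dimension at most $1+n^2-(s+1)^2$, and this set is invariant under scalars. Its intersection with $\mathrm{SL}_n$ therefore has codimension at least $(s+1)^2-1$. Taking $s=\lfloor n/c(w)\rfloor$ gives codimension at least
$$
\delta(n,w):=\bigl(\lfloor n/c(w)\rfloor+1\bigr)^2-1 .
$$

Finite fields are not large, but their ultraproducts are. This gives the following consequence.

**Theorem 6.2.** *Let $w$ be non-trivial and not a proper power, and let $n\ge c(w)$. For all $q\ge q_0(n,w)$, every $g\in\mathrm{SL}_n(\mathbb F_q)$ with $\nu(g)\le n/c(w)$ is a value of $w$. The proportion of elements of $\mathrm{SL}_n(\mathbb F_q)$ that are not values is $O_{n,w}(q^{-\delta(n,w)})$.*

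*Proof.* The condition $\nu(g)\le s$ says that there are $b_1,\dots,b_s$ such that the vectors $g^jb_i$ with $j<n$ span the space. So for fixed $n$ and $w$, the first assertion about a given field is a first-order sentence.

If it failed for infinitely many $q$, it would fail in a non-principal ultraproduct of the corresponding fields. Such a field is pseudo-algebraically closed [1], and hence large. This contradicts Theorem 5.3.

The matrices left out are the points of a fixed closed subscheme of $\mathrm{SL}_n$ over $\mathbb Z$ whose fibres have codimension at least $\delta(n,w)$. This gives the bound on the proportion. ∎

## 7. Concluding remarks

We have shown that every non-trivial word attains every admissible spectrum in $\mathrm{SL}_n(\mathbb C)$ for large $n$. If the word is not a proper power, it attains every matrix without a large eigenspace. Both facts come from a degeneration in which the word behaves as though one of its letters occurred only once.

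Two parts of the surjectivity question for $\mathrm{PGL}_n(\mathbb C)$ lie beyond this argument. The first is small rank. Our construction needs room for a permutation representation adapted to $w$, so it gives no information about $\mathrm{SL}_3$. The second concerns matrices with large eigenspaces, such as involutions and complex reflections. The single maximal point $x_1$ supplies only $s$ free columns in dimension at least $ms$, and this is what limits $\nu(g)$.

It is also natural to ask whether $c(w)$ can be taken polynomial in the length of $w$, and whether $q_0$ in Theorem 6.2 can be made independent of $n$. An orthogonal version of Proposition 5.1 would be the main step towards the remaining infinite family, $D_{2k+1}$.

## Appendix A. Large fields

**Definition A.1** (Pop [16]). A field $K$ is *large* if, on every irreducible $K$-variety with a smooth $K$-point, the $K$-points are Zariski dense.

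Equivalent formulations are given in [16, Proposition 1.1]. Algebraically closed fields, real closed fields, fields with a non-trivial Henselian valuation, and pseudo-algebraically closed fields are all large. Over a local field, the next lemma is a form of the implicit function theorem.

**Lemma A.2.** *Let $K$ be large, let $Y$ and $Z$ be smooth $K$-varieties, and let $(\varepsilon,y)\mapsto\Psi_\varepsilon(y)$ be a $K$-morphism $\mathbb A^1\times Y\to Z$. Suppose that $\Psi_0$ has value $g$ and surjective differential at a point $y_0\in Y(K)$. Then there are $\varepsilon\in K^\times$ and $y\in Y(K)$ such that $\Psi_\varepsilon$ has value $g$ and surjective differential at $y$.*

*Proof.* Let $\Omega$ be the open set of pairs $(\varepsilon,y)$ for which $\Psi_\varepsilon$ has surjective differential at $y$. The map $(\varepsilon,y)\mapsto(\varepsilon,\Psi_\varepsilon(y))$ is smooth on $\Omega$. Hence $\Omega\cap\Psi^{-1}(g)$ is smooth over $\mathbb A^1$. Its irreducible component through $(0,y_0)$ has a smooth $K$-point and has open image in $\mathbb A^1$. The $K$-points of this component are dense, so one of them has $\varepsilon\ne0$. ∎
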